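# Validity of the soliton limit of the Whitham equations for the defocusing nonlinear Schrödinger equation in two and higher spatial dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The soliton limit of the Whitham modulation equations for the defocusing nonlinear Schrödinger (NLS) equation is justified rigorously in every dimension $N\ge2$, on an arbitrary analytic mean flow without vacuum and with an external potential. A smooth closed moving hypersurface is shown to carry a dark soliton of the NLS equation, for a short time independent of the dispersion parameter $\varepsilon$, if and only if it obeys the modulation equations. The error is $O(\varepsilon)$ in the maximum norm, and no smallness or symmetry is required of the soliton or of the flow. The order-one phase correction generated by the soliton is shown to solve an explicit acoustic transmission problem. The transverse instability of dark solitons is overcome by constructing exponentially accurate approximate solutions in imaginary time.

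## 1. Introduction

The defocusing nonlinear Schrödinger (NLS) equation is a basic model for Bose–Einstein condensates and for light in self-defocusing media. When dispersion is weak, its solutions contain oscillations and dark solitons that are much narrower than the surrounding flow. In two and three dimensions a dark soliton is a thin layer around a moving curve or surface, and one would like to predict its motion.

Whitham theory [29] provides such a prediction. The NLS-Whitham equations were obtained in two dimensions by Ablowitz, Cole and Rumanov [2], and in any dimension by Abeya, Biondini and Hoefer [1]. In the soliton limit, the system of [1] becomes a closed set of equations for the mean flow and for the amplitude and direction of the soliton. Laws of motion for ring solitons and curved soliton stripes had been found earlier by perturbative and adiabatic arguments [17, 18, 19, 21]. All of these derivations are formal.

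Rigorous results cover other regimes. The mean flow without solitons is treated in [7, 12, 14, 15], and the linearized Whitham system is related to the spectrum of periodic waves in [6]. Small-amplitude, weakly transverse waves obey the Kadomtsev–Petviashvili equation [10]. In one dimension, asymptotic stability of dark solitons and their phase shelf were recently studied in [16]. Static black solitons near minimal surfaces are solutions of the Allen–Cahn equation [25], and moving interfaces have been constructed for real semilinear wave equations [11]. We know of no theorem on the motion of curved dark solitons of finite depth.

Here we prove that the soliton limit of [1] governs exact solutions of

$$
i\varepsilon\psi_t+\varepsilon^2\nabla^2\psi-2|\psi|^2\psi-V(t,\mathbf x)\psi=0 \tag{1.1}
$$

on a flat torus $\mathbb T^N$ of any size, with $N\ge2$. The equation in [1] is the case $V=0$. We also prove that no other law of motion is possible, and we find the equations for a leading-order phase correction that the modulation equations do not contain.

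There are two obstacles. First, dark solitons are transversely unstable [20, 27], with growth rates of order $1/\varepsilon$. We therefore need an approximate solution with residual $O(e^{-c/\varepsilon})$, as in analytic WKB theory [14, 28]. Second, a dark soliton exchanges mass with its background and radiates sound. At each order of the expansion one must solve a wave equation with jumps across the moving surface, and the solution must be analytic up to the surface from both sides. For an initial value problem, this imposes infinitely many compatibility conditions.

We deal with the second obstacle by working in imaginary time. Because the soliton is subsonic, the acoustic problem becomes elliptic, so its solutions are automatically analytic. Because the soliton is unstable, the equation for its displacement becomes hyperbolic. Both problems can then be solved in the same spaces without loss of derivatives. Imaginary time was used in a related way for linear Klein–Gordon fields in [13]. We also borrow a multiplier device from [5], nested-domain estimates from [23], and the use of $O(1/\varepsilon)$ shrinking domains from averaging theory [24].

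Section 2 gives the modulation equations in geometric form and states the results. Section 3 introduces a two-scale ansatz and proves that the modulation equations are necessary. Section 4 treats the linear problems in imaginary time, section 5 constructs the exact solutions, and section 6 contains concluding remarks. Longer calculations and the proofs of the linear estimates are in the Appendix.

## 2. Soliton limit of the NLS-Whitham equations and main results

### 2.1. Geometric form of the modulation equations

The mean flow satisfies

$$
S_t+|\nabla S|^2+2\rho+V=0,\qquad \rho_t+2\nabla\cdot(\rho\mathbf u)=0,\qquad \mathbf u=\nabla S. \tag{2.1}
$$

Throughout, $V$, $S$ and $\rho>0$ are real-analytic on $(-t_0,t_0)\times\mathbb T^N$ and satisfy (2.1). We write $A=\sqrt\rho$ and $\mathcal D=\partial_t+2\mathbf u\cdot\nabla$. The speed of sound is $2A$.

Let $\Gamma_t$ be a smooth family of compact embedded hypersurfaces, not necessarily connected, separating $\mathbb T^N$ into open sets $\Omega_\pm(t)$ with common boundary $\Gamma_t$. Let $\Sigma$ be the hypersurface they sweep out in space-time, and $d$ the signed distance to $\Gamma_t$, positive in $\Omega_+$. Put $\mathbf n=\nabla d$ and $\partial_n=\mathbf n\cdot\nabla$. An angle $\theta:\Sigma\to(0,\pi)$ fixes the depth $\rho\sin^2\theta$ of the soliton. With $\mathbf W=2\mathbf u-2A\cos\theta\,\mathbf n$, the soliton modulation equations are

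$$
d_t+\mathbf W\cdot\mathbf n=0,\qquad
(\partial_t+\mathbf W\cdot\nabla)\theta=2\sin\theta\left(\tfrac13A\,\nabla\cdot\mathbf n+\partial_nA\right)\quad\text{on }\Sigma. \tag{2.2}
$$

Appendix A.1 checks that, for $V=0$, this is the soliton limit of [1] restricted to one wave front.

Write $\Gamma_t$ as a graph and eliminate $\theta$ by the first equation. Then (2.2) becomes one analytic second-order equation, whose linearization has principal part

$$
(\partial_t+\mathbf W\cdot\nabla)^2+\tfrac43\rho\sin^2\theta\,\Delta_\Gamma \tag{2.3}
$$

(see section 5.2), where $\Delta_\Gamma$ is the Laplace–Beltrami operator of $\Gamma_t$. This operator is elliptic on $\Sigma$. Smooth solutions of analytic elliptic equations are analytic [22], so *every smooth solution of (2.2) on an open time interval is analytic*. Conversely, all analytic initial data for (2.1) and (2.2) give a local solution, by the Cauchy–Kovalevskaya theorem.

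### 2.2. Validity and necessity of the modulation equations

Let $\phi_\pm$ be real functions on $\overline{\Omega_\pm(t)}$ whose jump $[\![\phi]\!]=\phi_+-\phi_-$ equals $2\theta$ on $\Sigma$, and let $h$ be a real function on $\Sigma$. In $\Omega_\pm(t)$ define

$$
\psi_{\rm sol}=A\,e^{iS/\varepsilon+i\phi_\pm}\;e^{\mp i\theta}\Big\{\cos\theta+i\sin\theta\tanh\big[A\sin\theta\,(d/\varepsilon-h)\big]\Big\}. \tag{2.4}
$$

In the factor $e^{\mp i\theta}\{\cdots\}$, the functions $\theta$, $A$ and $h$ are evaluated at the nearest point of $\Gamma_t$. Outside a fixed tubular neighborhood of $\Gamma_t$, this factor is replaced by $1$.

The phases will solve the acoustic equation

$$
\mathcal A\phi_\pm:=\mathcal D\Big(\frac{\mathcal D\phi_\pm}{4\rho}\Big)-\frac1\rho\nabla\cdot(\rho\nabla\phi_\pm)=0\quad\text{in }\Omega_\pm(t), \tag{2.5a}
$$

with the following conditions on $\Sigma$:

$$
[\![\phi]\!]=2\theta,\qquad
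A\sin\theta\,[\![\partial_n\phi]\!]=\nabla\cdot\mathbf u-2\mathbf n\cdot\partial_n\mathbf u+2\cos\theta\,\partial_nA-\tfrac23A\cos\theta\,\nabla\cdot\mathbf n. \tag{2.5b}
$$

This is the multidimensional counterpart of the shelf known from one-dimensional perturbation theory [3, 8].

**Theorem 1 (validity).** *Let $(\Gamma_t,\theta)$ be a smooth solution of (2.2) for $|t|<t_0$. There exist constants $t_*,c,C,\varepsilon_0>0$, a solution $\phi_\pm$ of (2.5) analytic up to $\Sigma$, and an analytic function $h$ vanishing at $t=0$, all independent of $\varepsilon$, with the following property. For $0<\varepsilon<\varepsilon_0$, equation (1.1) has a solution $\psi^\varepsilon\in C([-t_*,t_*];H^N(\mathbb T^N))$ such that*

$$
\sup_{|t|\le t_*,\ \mathbf x\in\mathbb T^N}|\psi^\varepsilon-\psi_{\rm sol}|\le C\varepsilon. \tag{2.6}
$$

*The same bound holds for every solution whose initial value is within $e^{-c/\varepsilon}$ of $\psi^\varepsilon(0)$ in $H^N$.*

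**Theorem 2 (necessity).** *Let $\Gamma_t$, $\theta$, $h$ and $\phi_\pm$ be smooth on an open time interval, with $0<\theta<\pi$ and $[\![\phi]\!]=2\theta$. Suppose that, along a sequence $\varepsilon\to0$, equation (1.1) has solutions with $\sup|\psi^\varepsilon-\psi_{\rm sol}|=o(\varepsilon^{1/2})$. Then (2.2) holds. In particular, $\Sigma$ and $\theta$ are analytic.*

### 2.3. Radial and planar reductions

For a sphere of radius $R(t)$ in a uniform medium at rest, (2.2) gives

$$
R'=-2A\cos\theta,\qquad R^{N-1}\sin^3\theta=\text{const}.
$$

For $N=2$ this is the ring soliton law of [19]. For planar fronts $x_1=X(t)$ on a static background in a potential $V(x_1)$, one finds $X''=-V'(X)$. This is half the acceleration of a classical particle in the normalization (1.1), as predicted in [8]. Theorem 1 covers both cases, including turning points, where $\theta=\pi/2$ and the soliton is black.

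## 3. Two-scale form of the NLS equation

### 3.1. Outer and inner ansatz

By (2.1), the substitution $\psi=Ae^{iS/\varepsilon}\Psi$ turns (1.1) into

$$
E(\Psi):=i\varepsilon\mathcal D\Psi+\varepsilon^2A^{-1}\nabla^2(A\Psi)+2\rho(1-|\Psi|^2)\Psi=0. \tag{3.1}
$$

Away from $\Sigma$ we use $\Psi_\pm=(1+\varepsilon m_\pm)e^{i\phi_\pm}$, with $m_\pm$ and $\phi_\pm$ real. Then

$$
E(\Psi_\pm)=-\varepsilon(B_\pm+\varepsilon\tilde B_\pm)\Psi_\pm+i\varepsilon^2(M_\pm+\varepsilon\tilde M_\pm)e^{i\phi_\pm}, \tag{3.2}
$$

where, omitting the subscripts,

$$
\begin{aligned}
B&=\mathcal D\phi+4\rho m,&\tilde B&=|\nabla\phi|^2+2\rho m^2-\frac{\nabla^2(A(1+\varepsilon m))}{A(1+\varepsilon m)},\\
M&=\mathcal Dm+\rho^{-1}\nabla\cdot(\rho\nabla\phi),&\tilde M&=m\rho^{-1}\nabla\cdot(\rho\nabla\phi)+2\nabla m\cdot\nabla\phi .
\end{aligned}
$$

Note that $\mathcal A\phi_\pm=\mathcal D(B_\pm/4\rho)-M_\pm$.

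Near $\Sigma$, suppose that both $\Psi_+$ and $\Psi_-$ are defined, and introduce a fast variable $z=\xi(t,\mathbf x)/\varepsilon$. In this whole neighborhood put

$$
\phi=\tfrac12(\phi_++\phi_-),\quad \theta=\tfrac12[\![\phi]\!],\quad k=|\nabla\xi|,\quad \mathbf n=\nabla\xi/k,\quad \kappa=A\sin\theta/k,
$$

and define $\mathbf W$ as before. Primes denote $z$-derivatives. The profile $Q=\cos\theta+i\sin\theta\tanh\kappa z$ satisfies

$$
k^2Q''+2iAk\cos\theta\,Q'+2\rho(1-|Q|^2)Q=0. \tag{3.3}
$$

The linearization of (3.3) is

$$
Lv=k^2v''+2iAk\cos\theta\,v'+2\rho(1-|Q|^2)v-4\rho\,\mathrm{Re}(\bar Qv)Q .
$$

It is formally symmetric for $\langle v_1,v_2\rangle=\mathrm{Re}\int v_1\bar v_2\,dz$, and it annihilates $Q'$ and $iQ$.

With $\chi_\pm=\frac12(1\pm\tanh\kappa z)$ and a corrector $w(t,\mathbf x,z)$ that decays in $z$, the inner ansatz is

$$
\Psi_{\rm in}=\chi_+\Psi_++\chi_-\Psi_-+\varepsilon e^{i\phi}w=e^{i\phi}(Q+\varepsilon v),\qquad v=w+\sum_\pm\chi_\pm m_\pm e^{\pm i\theta}. \tag{3.4}
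$$

Let $\hat E$ be $E$ with each derivative $\partial$ replaced by $\partial+\varepsilon^{-1}(\partial\xi)\partial_z$. For any real function $p(t,\mathbf x)$, expansion gives

$$
e^{-i\phi}\Big(\hat E(\Psi_{\rm in})-\sum_\pm\chi_\pm E(\Psi_\pm)\Big)=i(H-\varepsilon p)(Q'+\varepsilon v')+\varepsilon R+\varepsilon^2\tilde R, \tag{3.5}
$$

where

$$
\begin{aligned}
H&=\mathcal D\xi-2Ak\cos\theta,\qquad R=Lv+ipQ'+f+\sum_\pm\chi_\pm e^{\pm i\theta}B_\pm,\\
f&=i\mathcal DQ-(\mathcal D\phi)Q+2\nabla\xi\cdot\nabla Q'+2i(\nabla\xi\cdot\nabla\phi)Q'+\rho^{-1}\nabla\cdot(\rho\nabla\xi)\,Q'.
\end{aligned}
$$

Equation (3.5) defines $\tilde R$, which is a polynomial in $\varepsilon$. We need two facts about it.

First, counting only derivatives in $(t,\mathbf x)$, it contains at most two derivatives of $\phi_\pm$, three of $\xi$, none of $p$, and two of $m_\pm$ and $w$. The second derivatives of $m_\pm$ and $w$ carry a factor $\varepsilon$.

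Second, let $Z^j$ be the space of $C^j$ functions with norm $\sum_{l\le j}\sup e^{\mu|z|}|\partial_z^lw|$, where $0<\mu<2\min\kappa$ is fixed. Every term on the left of (3.5) contains either $w$, or $\chi_+\chi_-$ times a function of polynomial growth. Hence $R$ and $\tilde R$ take values in $Z^N$ when $w$ takes values in $Z^{N+2}$, and they depend analytically on their arguments.

### 3.2. Solvability conditions

Define

$$
\begin{aligned}
G&=(\partial_t+\mathbf W\cdot\nabla)\theta-2\sin\theta\left(\tfrac13A\nabla\cdot\mathbf n+\partial_nA\right),\\
J&=2A\sin\theta\,\partial_n\theta-\nabla\cdot\mathbf u+2\mathbf n\cdot\partial_n\mathbf u-2\cos\theta\,\partial_nA+\tfrac23A\cos\theta\,\nabla\cdot\mathbf n .
\end{aligned}
$$

On $\Sigma$, the conditions $G=0$ and $J=0$ are the second equations of (2.2) and (2.5b), respectively. The next two lemmas are proved in Appendix A.2.

**Lemma 1.** *For arbitrary fields, $\langle f,Q'\rangle=-2G\sin^2\theta$. Up to linear combinations of $B_\pm$ with analytic coefficients,*

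$$
\langle R,Q'\rangle=-2G\sin^2\theta,\qquad A\langle R,iQ\rangle=kJ\sin\theta-2kG\cos\theta-\sin\theta\,\partial_nH. \tag{3.6}
$$

**Lemma 2.** *Let $\omega=(ie^{-z^2},ze^{-z^2})$. The map*

$$
(w,p,\lambda)\mapsto Lw+ipQ'-\lambda\cdot\omega
$$

*is an isomorphism from $\{w\in Z^{N+2}:\langle w,ie^{-z^2}\rangle=0\}\times\mathbb R\times\mathbb R^2$ onto $Z^N$, with inverse analytic in $(A,k,\theta)$. One has $\lambda=0$ exactly when the image is orthogonal to $Q'$ and $iQ$.*

### 3.3. Necessity of the modulation equations

We now prove Theorem 2. Extend $\theta$, $\phi$ and $h$ from $\Sigma$ as constants along normals. Put $\xi=d-\varepsilon h$ and $\Psi_0=e^{i\phi}Q(\xi/\varepsilon)$. Near $\Sigma$, the exact solution of (3.1) is $\Psi_0+r$ with $r=o(\varepsilon^{1/2})+O(|d|)$, and

$$
0=e^{i\phi}(iHQ'+\varepsilon f)+E'(\Psi_0)r+O(\varepsilon^2+|r|^2). \tag{3.7}
$$

By (2.1), the linearization $E'(\Psi_0)$ is symmetric for the real inner product with measure $\rho\,d\mathbf x\,dt$. Let $\zeta$ be a real test function supported near $\Sigma$, and let $d\Gamma$ denote surface measure.

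Test (3.7) against $Y=i\zeta e^{i\phi}Q'$. Since $E'(\Psi_0)Y=O(e^{-\mu|z|})$, we get

$$
\varepsilon\int_\Sigma\rho\zeta H\langle Q',Q'\rangle\,d\Gamma\,dt=o(\varepsilon).
$$

This gives the first equation of (2.2), and therefore $H=O(\varepsilon+|d|)$.

Next test against $Y=\zeta e^{i\phi}Q'$. The term $iHQ'$ drops out pointwise. Since $LQ'=0$, we now have $E'(\Psi_0)Y=O(\varepsilon e^{-\mu|z|})$. Thus

$$
\varepsilon^2\int_\Sigma\rho\zeta\langle f,Q'\rangle\,d\Gamma\,dt=o(\varepsilon^2),
$$

and Lemma 1 gives the second equation of (2.2). ∎

## 4. Linear problems in imaginary time

### 4.1. Coordinates and function spaces

From now on $(\Gamma_t,\theta)$ solves (2.2), and so is analytic. In Appendix A.3 we construct analytic coordinates $\mathbf x=\Phi(t,\mathbf a)$ for small $t$ such that $\Phi(0,\mathbf a)=\mathbf a$ and

$$
\Phi(t,\Gamma_0)=\Gamma_t,\qquad \Phi_t=\mathbf W\ \text{ for }\mathbf a\in\Gamma_0,\qquad |\Phi_t-2\mathbf u|<2A\ \text{ everywhere at }t=0. \tag{4.1}
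$$

We keep $\mathbf a$ real and set $t=i\tau$. Complex quantities such as $Q$ and $w$ are regarded as pairs of real functions, and each component is continued separately.

Fix finitely many analytic charts $(y,s)$ near $\Gamma_0$, where $s=d(0,\mathbf a)$ and $y$ is a coordinate of the nearest point of $\Gamma_0$. Elsewhere use Cartesian coordinates, also labeled $(y,s)$. Cover $\mathbb T^N$ by the interiors of finitely many closed coordinate cubes $K$, each either centered on $\Gamma_0$ or disjoint from it.

For $T\le1$ and a constant $0<\eta\le1$, associate with $K$ the weight

$$
\ell=T-|\tau|-\eta\,\mathrm{dist}(\mathbf a,K)
$$

and the patch $\{\ell>0\}$. For a multi-index $\beta$ in $(\tau,y,s)$ and a constant $0<b<1$, set

$$
c_\beta=\frac{b^{|\beta_y|+2\beta_\tau+3\beta_s}}{|\beta|!},\qquad
[f]=\sum_{|\beta|\ge1}c_\beta\sup\ell^{|\beta|-1/2}|\partial^\beta f|,
$$

$$
\|f\|_{r,T}=\max_K\sum_{|\alpha|\le r}\frac{\sup|\partial^\alpha f|+[\partial^\alpha f]}{\alpha!}. \tag{4.2}
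$$

We use three kinds of spaces with this norm.

- $\mathcal O^r_T(\Omega_\pm)$ consists of smooth functions on $(-T,T)\times\overline{\Omega_\pm(0)}$. The suprema are over the corresponding part of each patch.
- $\mathcal O^r_T(\mathrm{jet})$ consists of power series in $s$ with smooth coefficients on $(-T,T)\times\Gamma_0$. All derivatives are included, but the suprema are taken only on $s=0$.
- $\mathcal O^r_T(\Sigma)$ consists of the jets that are independent of $s$.

Each space restricts to the next with norm at most one. The same definitions apply to $Z^j$-valued functions. The following properties are checked in Appendix A.3.

**Lemma 3.**

1. *The scalar spaces are Banach algebras, and the norms are nondecreasing in $T$.*
2. *$\|f\|_{r+1,T-\delta}\le C\delta^{-1}\|f\|_{r,T}$.*
3. *$[f]\le CT^{1/2}\|\partial f\|_{0,T}$. On $\Omega_\pm$ and $\Sigma$, the norm $\|f\|_{r,T}$ controls the Hölder norm of class $C^{r,1/2}$.*
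4. *Each $f$ extends holomorphically to a complex neighborhood, independent of $f$, of the part $\tau=0$ of its domain, and is bounded there by $C\|f\|_{0,T}$. Conversely, if $f$ is holomorphic and bounded by one on a given such neighborhood, then $\|f\|_{r,T}\le C_r$ and $[f]\le CT^{1/2}$ for small $T$.*
5. *Division by $s$ is bounded from $\{f\in\mathcal O_T^{r+1}(\mathrm{jet}):f|_{s=0}=0\}$ to $\mathcal O_T^r(\mathrm{jet})$.*

### 4.2. Transmission and Cauchy problems

Choose $b$ and $\eta$ small, then the cubes small, and finally $T_0$ small. The next two lemmas then hold with bounds uniform in $T\in[T_0/2,T_0]$. Only $T_0$ depends on lower-order coefficients. The proofs are in Appendices A.4 and A.5.

**Lemma 4.** *The problem*

$$
\mathcal A\phi_\pm=F_\pm,\qquad [\![\phi]\!]=g_0,\qquad [\![\partial_s\phi]\!]=g_1\quad\text{at }s=0
$$

*has a bounded linear solution operator taking $F_\pm\in\mathcal O^0_T(\Omega_\pm)$, $g_0\in\mathcal O^2_T(\Sigma)$ and $g_1\in\mathcal O^1_T(\Sigma)$ to $\phi_\pm\in\mathcal O^2_T(\Omega_\pm)$.*

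**Lemma 5.** *Let $P$ have analytic coefficients and be of one of the following types:*

- *an operator of order $j=2$ on $\Sigma$ with principal part $\partial_\tau^2-\frac43\rho\sin^2\theta\,\Delta_\Gamma$;*
- *an operator of order $j=1$ on jets, equal to $\partial_\tau$ plus a spatial vector field vanishing at $s=0$.*

*For $r=0,1,2$ and $F\in\mathcal O^r_T$, the equation $Pg=F$ has a unique solution $g\in\mathcal O_T^{r+j}$ with zero Cauchy data at $\tau=0$. Moreover, $\|g\|_{r+j,T}\le C\|F\|_{r,T}$.*

A function is real for real $t$ exactly when it is fixed by the isometry $f(\tau,\mathbf a)\mapsto\overline{f(-\tau,\mathbf a)}$. Our equations, written in the variable $t$, commute with this isometry. We average each solution operator with its conjugate under the isometry, so that real data give real solutions.

## 5. Construction of exact solutions of the NLS equation

### 5.1. Leading order and extended system

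The unknowns are $X=(\phi_\pm,m_\pm,\xi,p,w,\lambda)$. The first two are defined on $\Omega_\pm$ and the others are jets. We normalize $w$ as in Lemma 2 and require $\lambda=0$ on $\Sigma$.

The leading term $X_0$ is built in three steps.

1. Solve (2.5) by Lemma 4, and define $m_{0\pm}$ by $B_\pm=0$. Then $M_\pm=0$ as well. By Lemma 3(4), these functions are analytic for small real $t$ and extend across $\Sigma$. This extends $\theta=\frac12[\![\phi_0]\!]$ off $\Sigma$.
2. Solve $H=0$ near $\Gamma_0$, with $\xi_0=d$ at $t=0$, by the Cauchy–Kovalevskaya theorem. The hypersurfaces $\{\xi_0=0\}$ and $\Gamma_t$ both start from $\Gamma_0$ and have normal velocity $2\mathbf u\cdot\mathbf n-2A\cos\theta$. They coincide by uniqueness, so $\xi_0/s$ is analytic and nonzero.
3. Solve $R=\lambda_0\cdot\omega$ for $(w_0,p_0,\lambda_0)$ by Lemma 2. On $\Sigma$ we have $G=J=0$, so Lemmas 1 and 2 give $\lambda_0=0$ there.

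Off $\Sigma$ the solvability conditions need not hold. Following [5], we compensate with a term that vanishes when $z=\xi/\varepsilon$. The extended system $\mathcal F(X)=0$ is

$$
B_\pm+\varepsilon\tilde B_\pm=0,\quad M_\pm+\varepsilon\tilde M_\pm=0,\quad H-\varepsilon p=0,\quad R+\varepsilon\tilde R-\frac{\xi-\varepsilon z}{\xi_0}\,\lambda\cdot\omega=0. \tag{5.1}
$$

We assign the following regularity indices $r$:

| Unknown | $\phi_\pm$ | $m_\pm$ | $\xi$ | $p,w,\lambda$ |
|---|---|---|---|---|
| Index | 2 | 1 | 3 | 1 |

| Equation in (5.1) | first | second | third | fourth |
|---|---|---|---|---|
| Index | 1 | 0 | 2 | 1 |

Let $\mathcal X_T$ and $\mathcal Y_T$ be the corresponding products of the spaces $\mathcal O^r_T$. Substituting $X=X_0+\varepsilon X_1$ gives

$$
\mathcal F(X_0+\varepsilon X_1)=\varepsilon\big(\mathcal LX_1+\mathcal N_0+\mathcal N(\varepsilon,X_1)\big). \tag{5.2}
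$$

Here $\mathcal N_0$ is a fixed analytic function and $\mathcal N(0,\cdot)=0$. With a dot denoting linearization at $X_0$ in the direction $X_1$,

$$
\mathcal LX_1=\big(\dot B_\pm,\ \dot M_\pm,\ \dot H,\ \dot R-\lambda_1\cdot\omega-\xi_1(\lambda_0/\xi_0)\cdot\omega\big).
$$

### 5.2. Solution of the linearized system

**Lemma 6.** *For every sufficiently small $T_0$, the operator $\mathcal L$ has right inverses $\mathcal G_T:\mathcal Y_T\to\mathcal X_T$, bounded uniformly in $T\in[T_0/2,T_0]$.*

*Proof.* Consider $\mathcal LX_1=F=(F_B,F_M,F_H,F_R)$, and put $\theta_1=\frac12[\![\phi_1]\!]$. The third equation is

$$
(\partial_t+\mathbf W\cdot\nabla)\xi_1+2Ak\sin\theta\,\theta_1=F_H. \tag{5.3}
$$

At $X_0$, the quantities $R$, $B_\pm$, $G$, $J$ and $\nabla H$ vanish on $\Sigma$. Linearize (3.6) there, and pair the fourth equation with $Q'$ and $iQ$. If the first and third equations hold, the condition $\lambda_1|_\Sigma=0$ is then equivalent to

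$$
\dot G=F_G+c_G\xi_1,\qquad \dot J=F_J+c_J\xi_1\quad\text{on }\Sigma.
$$

Here $c_G$ and $c_J$ are analytic. The functions $F_G$ and $F_J$ are linear in the traces of $F_B$, $\partial_nF_H$ and $F_R$, so they lie in $\mathcal O^1_T(\Sigma)$.

The vector $\dot{\mathbf n}=\nabla_\Gamma\xi_1/k$ is tangent to the level sets of $\xi_0$. Hence $\nabla\cdot\dot{\mathbf n}$ equals $\Delta_\Gamma\xi_1/k$ plus a term linear in $\nabla_\Gamma\xi_1$. The two conditions become

$$
(\partial_t+\mathbf W\cdot\nabla)\theta_1-\frac{2A\sin\theta}{3k}\Delta_\Gamma\xi_1+\cdots=F_G, \tag{5.4a}
$$

$$
A\sin\theta\,[\![\partial_n\phi_1]\!]+\frac{2A\cos\theta}{3k}\Delta_\Gamma\xi_1+\cdots=F_J. \tag{5.4b}
$$

The omitted terms are linear in $\theta_1$, $\xi_1$ and $\nabla_\Gamma\xi_1$, with analytic coefficients. We solve the equations in the following order.

*Step 1.* On $\Sigma$, eliminate $\theta_1$ between (5.3) and (5.4a). This gives an equation for $\xi_1|_\Sigma$ with principal part (2.3) and right side in $\mathcal O^1_T$. By (4.1), $\partial_t+\mathbf W\cdot\nabla=-i\partial_\tau$ on $\Sigma$. Lemma 5 therefore gives $\xi_1|_\Sigma\in\mathcal O^3_T$ with zero Cauchy data. Then (5.3) defines $\theta_1|_\Sigma\in\mathcal O^2_T$, and (5.4b) defines $[\![\partial_n\phi_1]\!]\in\mathcal O^1_T$.

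*Step 2.* These traces determine $[\![\phi_1]\!]\in\mathcal O_T^2(\Sigma)$ and $[\![\partial_s\phi_1]\!]\in\mathcal O_T^1(\Sigma)$. Use Lemma 4 to solve $\mathcal A\phi_1=\mathcal D(F_B/4\rho)-F_M$ with these jumps. Set $m_1=(F_B-\mathcal D\phi_1)/4\rho$ on each side. The first two equations now hold.

*Step 3.* The jet $\theta_1\in\mathcal O^2_T$ is now known. Solve (5.3) by the first-order case of Lemma 5, obtaining $\xi_1\in\mathcal O^3_T(\mathrm{jet})$. Its trace agrees with that of step 1, because both vanish at $\tau=0$ and have the same $\tau$-derivative.

*Step 4.* Solve the fourth equation for $(w_1,p_1,\lambda_1)\in\mathcal O^1_T$ by Lemma 2. By (5.4), $\lambda_1=0$ on $\Sigma$. ∎

### 5.3. Exponentially accurate solutions of the extended system

Use Lemma 6 once to find $X_*$ with $\mathcal LX_*=-\mathcal N_0$. By Lemma 3(4), we may decrease $T_0$ so that $X_*$ has finite norms of every index. From here on, $T_0$ is fixed.

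Given an integer $\nu\ge1$ and a small constant $\gamma>0$, set

$$
\delta=T_0/(2\nu),\qquad T_j=T_0-j\delta,\qquad \varepsilon_1=\gamma\delta .
$$

For the moment regard $\varepsilon$ as an indeterminate. Let $\mathfrak A^r$ be the space of polynomials $\sum_{j\le\nu}\varepsilon^jf_j$ with $f_j\in\mathcal O^r_{T_j}$, with norm $\sum_j\varepsilon_1^j\|f_j\|_{r,T_j}$. It is a Banach algebra under multiplication modulo $\varepsilon^{\nu+1}$. By Lemma 3(2), multiplication by $\varepsilon$ gains a derivative:

$$
\|\varepsilon f\|_{\mathfrak A^{r+1}}\le C\gamma\|f\|_{\mathfrak A^r}. \tag{5.5}
$$

Here and below, $C$ is independent of $\nu$ and $\gamma$. Define $\mathfrak X$ and $\mathfrak Y$ in the same way from $\mathcal X_{T_j}$ and $\mathcal Y_{T_j}$. Applying $\mathcal G_{T_j}$ to the $j$th coefficient gives a right inverse $\mathcal G:\mathfrak Y\to\mathfrak X$ of $\mathcal L$, with norm at most $C$.

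Suppose that $l$ derivatives of an unknown of index $r$ occur in an equation of index $r'$. Call $l+r'-r$ the *excess*. The formulas of section 3.1 show the following.

- In $B$, $M$, $H$ and $R$, no excess is positive.
- In the terms $\tilde B$, $\tilde M$, $p$ and $\tilde R$ of (5.1), the excess is at most one, except for $\varepsilon\nabla^2m_\pm$ and $\varepsilon\nabla^2w$, where it is two.
- The multiplier term contributes $-(\xi_1-z)(\varepsilon\lambda_1/\xi_0)\cdot\omega$ to $\mathcal N$. It has excess one by Lemma 3(5).

Since $X=X_0+\varepsilon X_1$, each derivative of $X_1$ with excess $j>0$ enters $\mathcal N$ with its own factor $\varepsilon^j$. By (5.5), this product lies in the algebra of the relevant equation, with norm at most $C\gamma\|X_1\|_{\mathfrak X}$.

Every term of the Taylor series of $\mathcal N$ contains at least one factor $\varepsilon$. By Lemma 3(4) and Cauchy's inequalities, the series converges in $\mathfrak Y$ on the unit ball about $X_*$ when $\gamma$ is small. Its Lipschitz constant on that ball is at most $C\gamma$. Moreover, $\|\mathcal N(\varepsilon,X_*)\|_{\mathfrak Y}\le C\varepsilon_1$, because $X_*$ is a fixed function with finite norms of every index.

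Fix $\gamma$ so small that

$$
Y\mapsto-\mathcal G\mathcal N(\varepsilon,X_*+Y)
$$

maps the unit ball of $\mathfrak X$ into itself with Lipschitz constant at most $1/2$. Its fixed point is real and satisfies $\|Y\|_{\mathfrak X}\le C\varepsilon_1$. For $X_1=X_*+Y$, the expression (5.2) vanishes modulo $\varepsilon^{\nu+1}$.

Now let $\varepsilon$ be a complex number with $|\varepsilon|\le\varepsilon_1$. Since all $T_j\ge T_0/2$, Lemma 3(4) shows that $X_1$ is holomorphic and bounded on a complex neighborhood of $t=0$, uniformly in $\nu$. On a smaller neighborhood the same holds for $\mathcal F(X_0+\varepsilon X_1)$. This function is also holomorphic in $\varepsilon$, and the Schwarz lemma bounds it by $C2^{-\nu}$ for $|\varepsilon|\le\varepsilon_1/2$.

For a given small $\varepsilon>0$, take $\nu=\lfloor\gamma T_0/(4\varepsilon)\rfloor$, so that $2\varepsilon\le\varepsilon_1\le4\varepsilon$. We have obtained

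$$
X=X_0+\varepsilon X_*+O(\varepsilon^2),\qquad \mathcal F(X)=O(e^{-c/\varepsilon}). \tag{5.6}
$$

These bounds hold for real $t$ in a fixed interval, with any fixed number of derivatives in $(t,\mathbf x)$. The inner components are defined in a fixed neighborhood of $\Sigma$, and the outer components extend to that neighborhood.

### 5.4. Error estimate and proof of Theorem 1

Let $\zeta(d)$ be a smooth cutoff, equal to one near $d=0$, with sufficiently small support independent of $\varepsilon$. In $\Omega_\pm(t)$ define

$$
\psi_{\rm app}=Ae^{iS/\varepsilon}\big(\zeta\,\Psi_{\rm in}|_{z=\xi/\varepsilon}+(1-\zeta)\Psi_\pm\big).
$$

The multiplier term in (5.1) vanishes at $z=\xi/\varepsilon$. Where $\zeta'\ne0$, the difference $\Psi_{\rm in}-\Psi_\pm$ is exponentially small. Hence, after decreasing $c$, equations (3.2), (3.5) and (5.6) show that $\psi_{\rm app}$ solves (1.1) up to $O(e^{-c/\varepsilon})$ in the norm

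$$
\|g\|_\varepsilon=\sum_{|\alpha|\le N}\|(\varepsilon\partial_{\mathbf x})^\alpha g\|_{L^2}.
$$

The free Schrödinger flow preserves this norm, and $\|g_1g_2\|_\varepsilon\le C\varepsilon^{-N/2}\|g_1\|_\varepsilon\|g_2\|_\varepsilon$. The functions $(\varepsilon\partial_{\mathbf x})^\alpha\psi_{\rm app}$, $|\alpha|\le N$, are uniformly bounded.

Let $\psi_{\rm app}+r$ be a local $H^N$ solution of (1.1) with $\|r(0)\|_\varepsilon\le Ce^{-c/\varepsilon}$. As long as $\|r\|_\varepsilon\le\varepsilon^{N/2}$, Duhamel's formula gives

$$
\|r(t)\|_\varepsilon\le Ce^{-c/\varepsilon}+\frac{C_1}{\varepsilon}\left|\int_0^t\big(\|r(t')\|_\varepsilon+e^{-c/\varepsilon}\big)dt'\right|.
$$

By Gronwall's inequality, $\|r(t)\|_\varepsilon\le Ce^{(C_1|t|-c)/\varepsilon}$. Choose $t_*\le c/(2C_1)$ within the interval of (5.6). For small $\varepsilon$ the solution then exists on $[-t_*,t_*]$, and $r$ is exponentially small in $L^\infty$. We take $\psi^\varepsilon$ to be the solution with $r(0)=0$.

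It remains to compare $\psi_{\rm app}$ with (2.4). Take $\phi_\pm=\phi_{0\pm}$ and $h=-\xi_*/|\nabla\xi_0|$ on $\Sigma$. By step 1 of Lemma 6, $h=0$ at $t=0$. By (3.4) and (5.6),

$$
\Psi_{\rm in}=e^{i\phi_{0\pm}}e^{\mp i\theta}Q+O(\varepsilon),\qquad
\kappa\xi/\varepsilon=(A\sin\theta)|_\Sigma\,(d/\varepsilon-h)+O(\varepsilon+|d|+d^2/\varepsilon).
$$

Also $\theta=\theta|_\Sigma+O(\varepsilon+|d|)$. In $\Omega_\pm$, the function $e^{\mp i\theta}Q-1$ and its derivatives with respect to $\theta$ and $\kappa z$ are $O(e^{-c|d|/\varepsilon})$. These replacements therefore change $\Psi_{\rm in}$ by $O(\varepsilon)$, which proves (2.6). ∎

## 6. Discussion and perspectives

Theorems 1 and 2 characterize, locally in time, the smooth hypersurfaces that can carry a dark soliton on an analytic mean flow: they are exactly the solutions of the soliton limit of the NLS-Whitham equations. Thus the modulation equations describe exact solutions over a number of order $1/\varepsilon$ of instability times. The initial data have to be carefully prepared, as one expects for an unstable object. The construction selects one solution of (2.5), and we do not claim that it is unique.

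Several questions remain. The time $t_*$ may be much shorter than the lifespan of the modulation solution, and its optimal value should be related to the onset of vortex formation. We have not treated the finite-wavenumber system of [1], nor the passage from it to the soliton limit at the edge of a dispersive shock wave. Finally, the main structural inputs were that the soliton is subsonic and that (2.3) is elliptic. This suggests that the method may extend to other nonlinearities and to Euler–Korteweg fluids.

## Appendix

### A.1. Comparison with the equations in Riemann-type variables

In this subsection only, $q$, $p$, $r_j$ and $a_j$ have the meanings given to them in [1], and $V=0$. Let $N=2$. With $q=\xi_y/\xi_x$, the equation for $q$ in [1] is obtained by differentiating $\xi_t+\mathbf W\cdot\nabla\xi=0$. It thus expresses the first equation of (2.2) for each front $\xi=\text{const}$.

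Choose axes so that $q=0$ at a given point. To first order in $q$, the soliton limit has

$$
r_{1,4}=\tfrac12u_1\mp A,\qquad r_2=r_3=\tfrac12u_1-A\cos\theta,\qquad p=u_2-qu_1.
$$

At that point $a_2=-u_1A\cos\theta-\frac23\rho\sin^2\theta$, and the equation for $r_2$ reads

$$
(\partial_t+\mathbf W\cdot\nabla)r_2=-a_2q_y+A\cos\theta\,p_y=\tfrac23\rho\sin^2\theta\,\nabla\cdot\mathbf n+A\cos\theta\,\partial_yu_2 .
$$

Substituting $\mathcal Du_1=-4AA_x$ and $\mathcal DA=-A\nabla\cdot\mathbf u$ reduces this to $AG\sin\theta=0$.

The calculation for $N\ge3$ is the same. There we take the coefficient of $\mathbf D_\flat\cdot\mathbf p$ to be the one in the two-dimensional system, to which it must reduce. The arXiv version of [1] prints $1/4$ in place of $1/2$ in that coefficient.

### A.2. Calculation of the solvability conditions

*Proof of Lemma 1.* The terms $Lv$, $iQ'$ and $Q$ are orthogonal to $Q'$. Moreover,

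$$
\langle i\mathcal DQ,Q'\rangle=-2\sin^2\theta\,\mathcal D\theta,\qquad \langle Q',Q'\rangle=\frac{4A\sin^3\theta}{3k}.
$$

Therefore

$$
\langle f,Q'\rangle=-2\sin^2\theta\,\mathcal D\theta+\frac4{3\rho}\nabla\cdot(A^3\sin^3\theta\,\mathbf n)=-2G\sin^2\theta,
$$

which also gives the first identity in (3.6).

For the second identity, note that $\langle g,iQ\rangle=\int\mathrm{Im}(\bar Qg)\,dz$. Using (3.3), we have

$$
\begin{aligned}
\mathrm{Im}(\bar QLv)&=\partial_z\big(k^2\,\mathrm{Im}(\bar Qv'-\bar Q'v)+2Ak\cos\theta\,\mathrm{Re}(\bar Qv)\big),\\
2\,\mathrm{Im}(\bar Q\nabla Q')&=\nabla\,\mathrm{Im}(\bar QQ')+\partial_z\,\mathrm{Im}(\bar Q\nabla Q).
\end{aligned}
$$

Also $\int(|Q|^2-1)\,dz=-2k\sin\theta/A$ and $\int\mathrm{Im}(\bar QQ')\,dz=\sin2\theta$. Modulo $B_\pm$, it follows that

$$
\langle R,iQ\rangle=2Ak\cos\theta\,[\![m]\!]+2k\,\partial_n\theta-\mathcal D\Big(\frac{k\sin\theta}{A}\Big)+\frac1\rho\nabla\cdot(\rho\sin2\theta\,\nabla\xi).
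$$

Modulo $B_\pm$ we have $[\![m]\!]=-\mathcal D\theta/2\rho$. We also substitute

$$
\mathcal DA=-A\nabla\cdot\mathbf u,\qquad \mathcal Dk=\partial_nH-2k\,\mathbf n\cdot\partial_n\mathbf u+2\partial_n(Ak\cos\theta).
$$

The terms in $\partial_nk$ cancel, leaving

$$
\begin{aligned}
\frac{A\langle R,iQ\rangle+\sin\theta\,\partial_nH}{k}={}&-2\cos\theta\,\mathcal D\theta+2A(1+\cos^2\theta)\,\partial_n\theta\\
&+\sin\theta\,\big(2\mathbf n\cdot\partial_n\mathbf u-\nabla\cdot\mathbf u+2\cos\theta\,(\partial_nA+A\nabla\cdot\mathbf n)\big).
\end{aligned}
$$

Expressing $\mathcal D\theta$ through $G$ turns the right side into $J\sin\theta-2G\cos\theta$. ∎

*Proof of Lemma 2.* The coefficients of $L$ converge exponentially as $z\to\pm\infty$. Both limiting systems have exponents $\pm2\kappa,0,0$. The double zero gives one bounded solution and one linearly growing solution. Hence the bounded kernel of $L$ is spanned by $Q'$ and $iQ$.

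A first-order system with exponential dichotomies on both half-lines is Fredholm. Its index is the sum of the dimensions of the two decaying subspaces minus the size of the system [26]. With our weight, $L:Z^{N+2}\to Z^N$ thus has index $1+1-4=-2$, and the map in the lemma has index zero.

Both $Lw$ and $iQ'$ are orthogonal to $Q'$ and $iQ$. The matrix pairing $\omega$ with $(Q',iQ)$ is triangular with nonzero diagonal. This proves the last assertion of the lemma, and shows that $\lambda=0$ on the kernel.

Differentiating (3.3) gives $L\partial_\theta Q=2iAk\sin\theta\,Q'$. An element of the kernel therefore satisfies

$$
w+\frac{p\,\partial_\theta Q}{2Ak\sin\theta}=\alpha_1Q'+\alpha_2\,iQ
$$

with real $\alpha_1,\alpha_2$. As $z\to\pm\infty$, we have $\partial_\theta Q\to\pm ie^{\pm i\theta}$ and $iQ\to ie^{\pm i\theta}$, so $p=\alpha_2=0$. The normalization of $w$ gives $\alpha_1=0$. The map is thus an isomorphism. It is analytic in the parameters, and so is its inverse. ∎

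### A.3. Construction of the coordinates and properties of the norms

A closed real-analytic submanifold of Euclidean space is the zero set of a global analytic function, and every analytic function on it extends analytically to the whole space [9]. We apply this after embedding $\mathbb T^N$ and $(-t_0,t_0)\times\mathbb T^N$ in Euclidean spaces.

At $t=0$, the field $\mathbf W-2\mathbf u$ on $\Gamma_0$ has length $2A|\cos\theta|<2A$. Let $\mathbf v_1$ be an analytic extension. Cut it off to obtain a smooth field $\mathbf v_2$ that equals $\mathbf v_1$ near $\Gamma_0$ and satisfies $|\mathbf v_2|<2A$ everywhere. Let $g$ be analytic with zero set $\Gamma_0$, and approximate $(\mathbf v_2-\mathbf v_1)/g$ uniformly by a trigonometric polynomial $\mathbf v_3$. Then $\mathbf v=\mathbf v_1+g\mathbf v_3$ is an analytic extension with $|\mathbf v|<2A$.

The flow of $\mathbf W$ starting on $\Gamma_0$ has the form $\mathbf a+t(2\mathbf u(0,\mathbf a)+\mathbf v(\mathbf a))+t^2\Xi(t,\mathbf a)$. Extending $\Xi$ analytically to all $\mathbf a$ defines $\Phi$ and proves (4.1).

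*Proof of Lemma 3.* Part 1 follows from Leibniz's rule, $\ell\le1$ and $\binom{\beta}{\alpha}c_\beta\le c_\alpha c_{\beta-\alpha}$. Part 2 follows from

$$
(j+1)(\ell-\delta)^{j-1/2}\le4\delta^{-1}\ell^{j+1/2}\qquad(j\ge1,\ \ell>\delta),
$$

together with $|\partial f|\le C\ell^{-1/2}[f]$.

The first assertion of part 3 is a shift of the index $\beta$. For the second, use $|\partial f|\le C(T-|\tau|)^{-1/2}[f]$ on $(-T,T)\times K$. Join two points at small distance $\sigma$ by a path that first moves each a distance $\sigma$ toward $\tau=0$. Integration along this path gives the bound $C\sigma^{1/2}[f]$.

Part 4 follows from Taylor's formula, $|\beta|!\le(N+1)^{|\beta|}\beta!$ and Cauchy's inequalities. Part 5 follows from $\partial^\beta(f/s)=(\beta_s+1)^{-1}\partial^\beta\partial_sf$ at $s=0$. ∎

### A.4. Estimates for the transmission problem

We prove Lemma 4. Let $D$ be the sum of the norms of the data. In this subsection, $C$ depends only on $\mathcal A$ and the charts, and $C_b$ depends also on $b$. The constant $C'$ may depend on all our choices, including $T_0$.

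*Existence.* At $\tau=0$, the principal symbol of $4\rho\mathcal A$ is

$$
(\zeta_0-i\mathbf v\cdot\boldsymbol\zeta)^2+4\rho|\boldsymbol\zeta|^2,\qquad \mathbf v=\Phi_t-2\mathbf u.
$$

By (4.1), its real part is positive definite. Extend $\mathcal A$ from small $|\tau|$ to a smooth strongly elliptic operator on $\mathbb T\times\mathbb T^N$. Gårding's inequality gives $\mathrm{Re}(\mathcal Ag,g)\ge c\|g\|_{H^1}^2-\Lambda\|g\|_{L^2}^2$.

Add to $\mathcal A$ a smooth nonnegative potential that vanishes for $|\tau|\le\tau_1$ and equals $\Lambda$ for $|\tau|\ge2\tau_1$. Since $\int_{|\tau|<2\tau_1}|g|^2\le C\tau_1\|g\|_{H^1}^2$, the new operator is coercive for small $\tau_1$. We take $T_0\le\tau_1$.

By Lemma 3(3), the data extend linearly to all $\tau\in\mathbb T$, in the classes $C^{0,1/2}$, $C^{2,1/2}$ and $C^{1,1/2}$ respectively. Subtract a piecewise $C^{2,1/2}$ function with the prescribed jumps, and apply the Lax–Milgram theorem.

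After reflection of one side, the jump conditions are boundary conditions for an elliptic system. They satisfy the complementing condition. Indeed, a decaying solution of the frozen homogeneous problem would solve a constant-coefficient ordinary differential equation on the whole line, and so would vanish. Schauder theory for such systems [4] gives $\|\phi_\pm\|_{C^{2,1/2}}\le C'D$. It also gives smoothness up to $s=0$ for $|\tau|<T$.

*Local estimate.* Let $\mathcal B$ be a ball of radius $\sigma\le1$ about a point $P_0$ of a patch. Apply the local $C^{3,1/2}$ estimate of [4] after subtracting first-order Taylor polynomials on each side and rescaling. For piecewise smooth $g$, this gives

$$
\sigma|\partial^3g(P_0)|\le C\|g\|_{C^2}+C\sum_{l=1,2}\sigma^l\Big(\|\partial^l\mathcal Ag\|+\|\partial^{l+2}[\![g]\!]\|+\|\partial^{l+1}[\![\partial_sg]\!]\|\Big). \tag{A.1}
$$

The norms are suprema over the two sides of $\mathcal B$ or over $\mathcal B\cap\{s=0\}$, and derivatives of jumps are tangential.

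*Higher derivatives.* Replace $\ell$ by $\ell-\delta$, so that all suprema are finite. The bounds below are uniform as $\delta\to0$. Writing $\phi$ for the pair $\phi_\pm$, set

$$
I_\beta=c_\beta\sup\ell^{|\beta|-1/2}|\partial^\beta\partial^2\phi|,\qquad I=\sum_{1\le|\beta|\le j_0}I_\beta .
$$

As in Lemma 3(3), the corresponding sums for $\phi$ and $\partial\phi$ are at most $CT^{1/2}I+C'D$. There are three cases.

(a) Let $|\beta|=1$. Apply (A.1), with $\sigma=\ell(P_0)/4$, to $\phi$ minus its second-order Taylor polynomials on each side. The right side is at most $C'\sigma^{1/2}D$, so $I_\beta\le C'D$.

(b) Let $|\beta|=j\ge2$ and $\beta_s=0$. Write $\partial^\beta=\partial_i\partial^{\beta'}$, and apply (A.1) to $g=\partial^{\beta'}\phi$ with $\sigma=\ell(P_0)/4j$. On $\mathcal B$, powers of $\ell$ up to order $j+2$ vary by a bounded factor. Multiply (A.1) by

$$
c_\beta\ell^{j-1/2}/\sigma\le4b\,c_{\beta'}\ell^{|\beta'|-1/2}.
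$$

The second derivatives in $\|g\|_{C^2}$ contribute $CbI_{\beta'}$. For the terms in the sum, note that

$$
c_{\beta'}\ell^{|\beta'|-1/2}\sigma^{|\alpha|}\le C_b\,c_{\beta'+\alpha}\ell^{|\beta'+\alpha|-1/2}\qquad(|\alpha|\le2).
$$

After summation over $\beta$, the data therefore contribute at most $C'D$. What remains is $\partial^\alpha[\mathcal A,\partial^{\beta'}]\phi$. In each of its terms, at least one derivative falls on a coefficient and at most $j+2$ fall on $\phi$. By the product inequality and Lemma 3(4), these terms sum to at most $C_bT^{1/2}I+C'D$.

(c) Let $\beta_s\ge1$. If $\partial_i\ne\partial_s$, then $\partial^\beta\partial_i\partial_l\phi=\partial^{\beta''}\partial_s\partial_l\phi$, where $\beta''$ is obtained from $\beta$ by changing one $\partial_s$ to $\partial_i$. Since $c_\beta\le b\,c_{\beta''}$, these components sum to at most $CbI$. The equation expresses $\partial_s^2\phi$ through these components, $F$ and lower derivatives. That component therefore contributes at most $(Cb+CT^{1/2})I+C'D$.

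Altogether,

$$
I\le(Cb+C_bT^{1/2})I+C'D.
$$

Choosing $b$ and then $T_0$ small gives $I\le2C'D$. Let $j_0\to\infty$ and $\delta\to0$. ∎

### A.5. Estimates for the Cauchy problems

We prove Lemma 5, beginning with $r=0$ on one patch.

*Frozen second-order operator.* Let $P_K$ be the principal part of $P$, frozen at $\tau=0$ and at the center of $K$. It is a wave operator with real constant coefficients. Let $c_0$ exceed its propagation speed in every chart, and take $\eta c_0\le1/2$. Consider the backward cone of speed $c_0$ from a point of weight $\ell$. At time distance $\sigma$, the weight on this cone is at least $\ell+\sigma/2$. In particular, the solution $g$ of $P_Kg=F$ with zero Cauchy data is defined on the whole patch.

Let $g_1$ be the initial velocity of a free wave with zero initial displacement. The local energy inequality, Sobolev embedding and scaling bound the first derivatives of this wave at time $\sigma$ by

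$$
C\sum_{l\le N}\sigma^l\sup|\partial_y^lg_1|,
$$

where the supremum is over the ball of radius $c_0\sigma$. For a spatial multi-index $\beta$ of length $j$, Duhamel's formula then gives

$$
|\partial^\beta\partial\partial_yg|\le C\sum_{l\le N}\sup\big(\ell^{j+l+1/2}|\partial_y^{l+1}\partial^\beta F|\big)\int_0^T\frac{\sigma^l\,d\sigma}{(\ell+\sigma/2)^{j+l+1/2}}. \tag{A.2}
$$

For $j=0$ the integral is bounded. For $j\ge1$ it is at most

$$
2^{l+1}\mathrm B(l+1,j-\tfrac12)\,\ell^{1/2-j}\le Cj^{-l-1}\ell^{1/2-j},
$$

where $\mathrm B$ is the beta function. Since $c_\beta j^{-l-1}\le C_bc_{\beta+\alpha}$ for $|\alpha|=l+1$, we can sum (A.2). Together with the equation for $\partial_\tau^2g$, this bounds all terms with $\beta_\tau=0$ in the norm of $\partial^2g$ by $C_b\|F\|_{0,T}$.

The terms with $\beta_\tau\ge1$ are absorbed as in case (c) above, by changing one $\partial_\tau$ to $\partial_y$ and gaining a factor $b$. With Lemma 3(3) and the zero Cauchy data, we obtain

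$$
\|g\|_{2,T}\le C_b\|F\|_{0,T},\qquad \|g\|_{1,T}\le C_bT^{1/2}\|F\|_{0,T}, \tag{A.3}
$$

with constants independent of $K$ and $T$.

*Frozen first-order operator.* Take $P_K=\partial_\tau$ and $g=\int_0^\tau F$. Consider $\partial^\beta\partial_ig$, where $\partial_i$ is spatial. If $\beta_\tau=0$, use the integral in (A.2) with $l=0$. If $\beta_\tau\ge1$, it is a derivative of $F$ of order $|\beta|$. Hence $\|g\|_{1,T}\le C_b\|F\|_{0,T}$.

*Variable coefficients.* In the second-order case, (A.3) and Lemma 3(4) show that $(P-P_K)P_K^{-1}$ has norm at most $C_b\,\mathrm{diam}\,K+O(T^{1/2})$ on $\mathcal O^0_T$. In the first-order case its norm is $O(T^{1/2})$, because the coefficients of $P-P_K$ vanish at $s=0$. For small cubes and small $T$, a Neumann series solves $Pg=F$ on the patch.

Elements of our spaces are analytic, and the equation determines the Taylor series of $g$ at $\tau=0$. The solution is therefore unique, and the solutions on overlapping patches agree.

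*Higher indices.* A spatial derivative $\partial_ig$ has zero Cauchy data and satisfies $P\partial_ig=\partial_iF+[P,\partial_i]g$. Induction on $r$ and uniqueness give the required bound for $\partial_ig$. The pure $\tau$-derivatives are bounded by the equation. ∎
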